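\documentclass[12pt,a4paper,reqno]{amsart}

\usepackage[lmargin=1.3in, rmargin=1.3in, tmargin=1.5in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\title{Representability of Noetherian PI rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{16R20, 16P40 (Primary), 16E30, 16S80 (Secondary)}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\lra}{\longrightarrow}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}
\theoremstyle{remark}
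\newtheorem{Rem}[Thm]{Remark}

\begin{document}

\begin{abstract}
It is an old question whether a left Noetherian PI ring containing a field embeds in a matrix ring over a commutative ring. Anan'in proved this for finitely generated algebras, and we prove it in general. The coefficients can be taken in a field for algebras of finite Gelfand--Kirillov dimension over a perfect field, but not in general, even for Artinian algebras of length two. For arbitrary left Noetherian PI rings, we obtain an embedding in the endomorphism ring of a finitely generated module over a commutative ring. The proof adapts a method from \cite{BLM} for carrying a lifting property through flat infinitesimal deformations.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Matrix rings over commutative rings satisfy polynomial identities, and the description of their subrings is a theme going back to Mal'cev \cite{Mal}. A ring is called \emph{weakly representable} if it is isomorphic to a subring of $M_n(C)$ for some $n$ and some commutative ring $C$, and \emph{representable} if $C$ can be taken to be a field. Semiprime PI rings are weakly representable by work of Amitsur \cite{Ami}. This breaks down in the presence of nilpotent ideals. Small constructed a finitely generated PI algebra which is not weakly representable \cite{Sma}, and Bergman showed that the finite ring $\End(\Z/p \oplus \Z/p^2)$ is not weakly representable either \cite{Ber74}.

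Small's algebra is not Noetherian, and Bergman's ring contains no field. This leaves the question whether a left Noetherian PI ring containing a field is representable, or at least weakly representable. Anan'in proved representability for finitely generated algebras \cite{Ana92}. Rowen and Small treated algebras which are finite modules over a Noetherian centre \cite{RS}. Greenfeld and Rowen extended this to further cases, including algebras which are finite over a commutative subalgebra isomorphic to their quotient by the nilradical \cite{GR}. That paper, the most recent account known to us, records the general question as open.

A Noetherian ring is a nilpotent extension of a semiprime one, so the question has the shape of a deformation problem. In a different context, Borges Marques, Lowen and Mertens showed that quasi-categories in modules survive levelwise flat infinitesimal deformation \cite{BLM}. They first exchange the defining condition for a better behaved lifting property. In an induction, this lifting property forces certain auxiliary modules to be flat, and flatness makes them compatible with tensor products \cite[\S 3.2]{BLM}. Being an $\Ext$-vanishing condition, the property is also closed under extensions \cite[\S 3.3]{BLM}. It can therefore be carried through the sequence $0 \to I \otimes X \to \bar{X} \to X \to 0$ of a square zero deformation. We follow the same plan.

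Our principal result is that \emph{every left Noetherian PI ring containing a field is weakly representable} (Theorem \ref{thmmain}). Finite dimensional representations are too few to prove this. We exchange them for ``bounded'' ones, which are built in finitely many steps from arbitrarily large multiples of finite dimensional representations (Definition \ref{defbounded}). A faithful bounded representation still yields matrices over a commutative ring (Proposition \ref{propmatrix}). Bounded representations are governed by a universal tower, and the role of the lifting property is played by an $\Ext$-vanishing condition against this tower. The central step is Theorem \ref{thmtensor}, in which the vanishing condition for $A/J$ forces a flatness property of the tower of $A$. Flatness in turn gives base change, and closure under extensions completes the induction (Theorem \ref{thmflat}).

The argument does not need a ground field, and shows that \emph{every left Noetherian PI ring embeds in the endomorphism ring of a finitely generated module over a commutative ring} (Theorem \ref{thmrings}). As for coefficients in a field, we prove that \emph{every left Noetherian PI algebra of finite Gelfand--Kirillov dimension over a perfect field is representable}, and we recover Anan'in's theorem (Theorem \ref{thmfield}). In general the strong form of the question has a negative answer, already for a flat first order deformation of a field (Example \ref{exdef}).

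Three other sources of ideas should be named. Our vanishing condition is modelled on Serre's good groups, and its use on the behaviour of profinite completion in group extensions \cite[I, \S 2.6]{Ser}. Systems of $\Tor$ groups with vanishing transition maps are familiar from work of Quillen \cite{Qui} and from pro-excision \cite{Mor}. Finally, \S \ref{paralmost} is a variant of the triangular embeddings of nilpotent algebras in \cite{Ana79} and \cite{Ber83}. We prove what we need in each case.

One refinement is left open. If $A$ is an algebra over a field $k$, our embedding in $M_n(C)$ can be chosen $k$-linear when $k$ is perfect, and more generally under the condition of Definition \ref{defadm}. For the remaining algebras over imperfect fields we only obtain an embedding of rings.

\section{Bounded representations}\label{parparbounded}

This section introduces the objects used in the proof. We fix coefficients in \S \ref{parsetup} and collect the facts we need on prime ideals in \S \ref{parprime}. Bounded representations are defined in \S \ref{parbounded}, and the two conditions on which our induction runs appear in \S \ref{partower}. In \S \ref{paralmost} we explain how commutative coefficient rings arise.

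\subsection{Coefficient setup}\label{parsetup}

Rings and their homomorphisms are unital, and ideals are two-sided unless stated otherwise. Throughout, $k \lra K$ is a homomorphism of one of two kinds:
\begin{enumerate}[(a)]
\item $k$ is a field and $K$ is an algebraically closed extension field;
\item $k = \Z/p^e$ and $K = W(\kappa)/p^e$, where $W(\kappa)$ is the ring of Witt vectors of an algebraically closed field $\kappa$ of characteristic $p$.
\end{enumerate}
Case (b) is only needed for Theorem \ref{thmrings}. In both cases $K$ is an Artinian local ring which is flat over $k$. We write $k_0$ and $\kappa$ for the residue fields of $k$ and $K$, so that $K \otimes_k k_0 = \kappa$. For a $k$-algebra $A$ we put $A_K = K \otimes_k A$.

\subsection{Prime PI rings}\label{parprime}

A \emph{PI ring} is a ring satisfying a monic polynomial identity over $\Z$. The only input from PI theory is Posner's theorem, in the following form \cite[Theorem 13.6.5]{MR}. If $A$ is a prime PI ring with centre $Z$, and $F$ is the fraction field of $Z$, then $Q = F \otimes_Z A$ is a finite dimensional central simple $F$-algebra containing $A$.

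For a prime ideal $P$ of a PI $k$-algebra $A$, we write $Z_P$, $F_P$ and $Q_P$ for the rings thus associated to $A/P$. The maximal ideal of $k$ is nilpotent, so $A/P$ is a $k_0$-algebra. An $A/P$-module is called \emph{torsion free} if it is so over $Z_P$.

\begin{Def}\label{defadm}
A $k$-algebra $A$ is \emph{admissible} if it is a left Noetherian PI ring and, for each prime ideal $P$, the field extension $k_0 \subseteq F_P$ is separable or finitely generated.
\end{Def}

Here separable extensions need not be algebraic: the requirement is that all finitely generated subextensions are separably generated. Quotients of admissible algebras are admissible.

\begin{Ex}\label{exadm}
If $k_0$ is perfect, every left Noetherian PI $k$-algebra is admissible. For any $k_0$, so is every finitely generated left Noetherian PI $k$-algebra $A$. Indeed, choose an $F_P$-basis of $Q_P$ containing $1$. The structure constants and the coordinates of the generators of $A$ generate a subfield of $F_P$ over $k_0$ which contains $Z_P$. Hence $F_P$ is finitely generated.
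\end{Ex}

\begin{Lem}\label{lemfilt}
Let $A$ be a left Noetherian PI ring. Every finitely generated left $A$-module has a finite filtration in which each factor is a torsion free $A/P$-module for some prime ideal $P$.
\end{Lem}

\begin{proof}
By the ascending chain condition, it is enough to find a nonzero submodule of this kind in any nonzero module. Choose a nonzero submodule $M$ whose annihilator $P$ is maximal among the annihilators of nonzero submodules. If $IJ \subseteq P$ for ideals $I, J$ with $J \not\subseteq P$, then $I + P$ kills $JM \neq 0$, whence $I \subseteq P$. So $P$ is prime. If a nonzero $c \in Z_P$ killed a nonzero $m \in M$, the annihilator of $Am$ would strictly contain $P$.
\end{proof}

\subsection{Bounded representations and open ideals}\label{parbounded}

Let $A$ be a $k$-algebra. A \emph{representation} of $A$ is a right $A_K$-module. It is \emph{finite} if it has finite length over $K$.

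A finite simple representation $S$ is a finite dimensional $\kappa$-vector space. Let $\fm_S \subseteq A_K$ be its annihilator. By Burnside's theorem, $A_K/\fm_S$ is a full matrix algebra over $\kappa$. Thus $\fm_S$ is a maximal ideal, and the representations killed by $\fm_S$ are the external tensor products $U \otimes_\kappa S$ with $U$ a $\kappa$-vector space. Let $P_S$ be the annihilator of $S$ in $A$. This is a prime ideal, because $SJ$ equals $0$ or $S$ for every ideal $J$ of $A$.

\begin{Def}\label{defbounded}
An ideal of $A_K$ is \emph{open} if it contains a product $\fm_{S_1} \cdots \fm_{S_r}$, where $r \geq 0$ and the $S_i$ are finite simple representations. A representation is \emph{bounded} if it is killed by an open ideal.
\end{Def}

Equivalently, a representation is bounded if it has a finite filtration with factors $U_i \otimes_\kappa S_i$. We stress that the $U_i$ may be infinite dimensional. Products of open ideals are open. Hence the open ideals are directed under reverse inclusion, and bounded representations are closed under subobjects, quotients and extensions.

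\begin{Rem}\label{remquot}
Let $B = A/J$. The image of $\fm_S$ in $B_K$ is the annihilator of $S$ if $SJ = 0$, and is all of $B_K$ otherwise. So the image $\bar{\fa} \subseteq B_K$ of an open ideal $\fa$ is open. Conversely, the preimage of an open ideal of $B_K$ is open. In particular, a representation of $B$ is bounded if and only if it is bounded over $A$.
\end{Rem}

\subsection{The universal tower}\label{partower}

The \emph{universal tower} of $A$ is the inverse system $X = X(A)$ of the algebras
$$X_\fa = A_K/\fa, \qquad \fa \text{ open}.$$
Each $X_\fa$ is a bounded representation. For any representation $W$ we put
$$H^i_A(W) = \colim_{\fa} \Ext^i_{A_K}(X_\fa, W).$$

\begin{Def}\label{defgood}
A representation $W$ is \emph{acyclic} if $H^i_A(W) = 0$ for all $i \geq 1$. The algebra $A$ is \emph{good} if all its bounded representations are acyclic.
\end{Def}

In degree one this is a lifting property against the inclusions $\fa \subseteq A_K$, and it always holds.

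\begin{Lem}\label{lemH1}
If $W$ is bounded, then $H^1_A(W) = 0$.
\end{Lem}

\begin{proof}
A class in $\Ext^1_{A_K}(X_\fa, W)$ is represented by a morphism $f: \fa \lra W$, and the transition maps are given by restriction. If $\fb$ is open with $W\fb = 0$, then $f$ vanishes on $\fa\fb$.
\end{proof}

An inverse system $(T_\fa)_\fa$ of abelian groups is \emph{pro-zero} if for every $\fa$ there is a $\fb \subseteq \fa$ such that $T_\fb \lra T_\fa$ is zero. If $T' \lra T \lra T''$ is levelwise exact and $T'$, $T''$ are pro-zero, then so is $T$.

\begin{Def}\label{defflat}
A left $A$-module $M$ is \emph{$X$-flat} if the system $\Tor_1^A(X_\fa, M)$ is pro-zero. It is \emph{separated} if the map
$$M \lra X_\fa \otimes_A M: m \longmapsto 1 \otimes m$$
is injective for some open $\fa$, and hence for all smaller ones. The tower $X$ is \emph{pro-flat} if every finitely generated left $A$-module is $X$-flat.
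\end{Def}

\subsection{Almost finite algebras}\label{paralmost}

We call a $K$-algebra $\Gamma$ \emph{almost finite} if it has a nilpotent ideal $N$ such that $\Gamma/N$ is a finitely generated $K$-module. Each $X_\fa$ is almost finite: if $\fa$ contains $\fm_{S_1} \cdots \fm_{S_r}$, take for $N$ the image of $\fm_{S_1} \cap \dots \cap \fm_{S_r}$.

Let $E$ be any $K$-algebra and let $n \geq 0$. A \emph{run} of a subset $T \subseteq \{1, \dots, n\}$ is a maximal nonempty set of consecutive integers in $T$. Let $C_T$ be the tensor product over $K$ of copies of $E$ indexed by the runs of $T$, with $C_\emptyset = K$, and put
$$C_n(E) = \bigoplus_{T \subseteq \{1, \dots, n\}} C_T.$$
We view a pure tensor in $C_T$ as a labelling of the runs of $T$ by elements of $E$. The product of $C_T$ and $C_{T'}$ is defined to be zero if $T$ meets $T'$. Otherwise, each run of $T \cup T'$ is a concatenation of runs of $T$ and of $T'$, and we label it by the product of their labels, read from left to right. This multiplication is associative since $E$ is. It is commutative since the order of the labels depends only on their positions. So $C_n(E)$ is a commutative $K$-algebra. It is local with nilpotent maximal ideal, because the $C_T$ with $T \neq \emptyset$ span a nilpotent ideal.

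For $0 \leq i < j \leq n$ and $a \in E$, let $[a]_{ij}$ denote the run $\{i+1, \dots, j\}$ labelled by $a$. The map $a \mapsto [a]_{ij}$ is $K$-linear and injective, and
\begin{equation}\label{eqruns}
[a]_{ij}\,[b]_{jl} = [ab]_{il}.
\end{equation}

\begin{Prop}\label{propmatrix}
Suppose $K$ is a field. Every nonzero almost finite $K$-algebra $\Gamma$ embeds in $M_d(C)$ for some $d$ and some commutative local $K$-algebra $C$ with nilpotent maximal ideal.
\end{Prop}

\begin{proof}
Enlarging $N$, we may assume that $\Gamma/N$ is semisimple. Refine the filtration by the powers of $N$ to a chain of right ideals $\Gamma = V^0 \supseteq \dots \supseteq V^{n+1} = 0$ with $V^i/V^{i+1} \cong U_i \otimes_K S_i$, where $S_i$ is a finite dimensional simple module and $U_i \neq 0$ is a vector space. Split this chain over $K$ and choose bases of the $S_i$. We obtain a decomposition
$$\Gamma \cong \bigoplus_{\alpha = 1}^d U_{i(\alpha)}, \qquad d = \sum_i \dim_K S_i.$$
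Let $E$ be the algebra of linear endomorphisms of $\bigoplus_i U_i$, acting on the right. Right multiplication by $a \in \Gamma$ has a matrix with entries $a_{\alpha\beta} \in \Hom_K(U_{i(\alpha)}, U_{i(\beta)}) \subseteq E$. The entry $a_{\alpha\beta}$ is zero if $i(\alpha) > i(\beta)$, and it is a scalar if $i(\alpha) = i(\beta)$.

Define $\rho(a) \in M_d(C_n(E))$ by keeping these zeros and scalars, and replacing $a_{\alpha\beta}$ by $[a_{\alpha\beta}]_{i(\alpha) i(\beta)}$ if $i(\alpha) < i(\beta)$. By \eqref{eqruns}, $\rho$ is a homomorphism of $K$-algebras. It is injective since $\rho(a)$ determines all the $a_{\alpha\beta}$.
\end{proof}

In case (b) the chain need not split over $K$, and we use the following substitute.

\begin{Prop}\label{propend}
Every almost finite $K$-algebra $\Gamma$ embeds in $\End_C(M)$ for some commutative $K$-algebra $C$ and some finitely generated $C$-module $M$.
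\end{Prop}

\begin{proof}
The opposite of $\Gamma$ is also almost finite, so it suffices to find $M$ with a faithful $C$-linear right action of $\Gamma$. Suppose $N^{n+1} = 0$, and consider the graded algebra $E$ with $E_0 = K$ and $E_j = N^j$ for $j \geq 1$. Summation defines a homomorphism $E \lra \Gamma$ with image $K1 + N$, for which $\Gamma$ is a finitely generated left $E$-module.

Put $C = C_n(E)$ and let $L$ be the free $C$-module on $m_0, \dots, m_n$. By \eqref{eqruns}, there is a $C$-linear right action of $E$ on $L$ given, for $a \in E_j$ with $j \geq 1$, by
$$m_i \cdot a = \begin{cases} [a]_{i,i+j}\, m_{i+j} & \text{if } i + j \leq n,\\ 0 & \text{otherwise.} \end{cases}$$
Define a $K$-linear map $\pi: L \lra E$ as follows. It sends $m_0$ to $1$, it sends $[b]_{0i}\, m_i$ to the degree $i$ component of $b$, and it kills $C_T\, m_i$ for $T \neq \{1, \dots, i\}$. If $T$ is disjoint from $\{i+1, \dots, i+j\}$, the union of the two sets equals $\{1, \dots, i+j\}$ exactly when $T = \{1, \dots, i\}$. Together with \eqref{eqruns} and $E_{>n} = 0$, this shows that $\pi$ is $E$-linear. It is surjective since $\pi(m_0) = 1$.

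Now $M = L \otimes_E \Gamma$ is finitely generated over $C$. It is faithful over $\Gamma$ because $\pi \otimes 1$ maps it onto the right module $\Gamma$.
\end{proof}

\section{Stability properties of bounded representations}\label{parparstab}

Throughout this section $A$ is a left Noetherian $k$-algebra with universal tower $X$. We show in \S \ref{parbase} that pro-flatness gives base change for the groups $H^i_A$. In \S \ref{partensor} we go in the other direction, and derive flatness statements for $A$ from goodness of its quotients. The representations which do not come from a proper quotient are dealt with in \S \ref{parexternal}. Closure under extensions is the subject of \S \ref{parext}.

\subsection{Base change}\label{parbase}

Let $B = A/J$, let $V$ be a representation of $A$ and let $W$ be a representation of $B$. As $K$ is flat over $k$, we have $\Tor^{A_K}_q(V, B_K) \cong \Tor^A_q(V, B)$. The change of rings spectral sequence \cite[XVI, \S 5]{CE} therefore reads
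\begin{equation}\label{eqss}
\Ext^p_{B_K}(\Tor^A_q(V, B), W) \Longrightarrow \Ext^{p+q}_{A_K}(V, W).
\end{equation}
It is natural in $V$. Taking $V = X_\fa$ and passing to the filtered colimit, we obtain
\begin{equation}\label{eqsscolim}
E_2^{p,q} = \colim_\fa \Ext^p_{B_K}(\Tor^A_q(X_\fa, B), W) \Longrightarrow H_A^{p+q}(W).
\end{equation}
Since $X_\fa \otimes_A B = B_K/\bar{\fa}$, Remark \ref{remquot} gives $E_2^{p,0} = H^p_B(W)$.

\begin{Prop}\label{propbase}
If $X$ is pro-flat, then $H^i_A(W) \cong H^i_B(W)$ for all $i$ and all representations $W$ of $B$.
\end{Prop}

\begin{proof}
As a left $A$-module, $B$ has a free resolution with finitely generated syzygies. By dimension shifting, $\Tor_q^A(X_\fa, B)$ is pro-zero for each $q \geq 1$. So \eqref{eqsscolim} is concentrated in the row $q = 0$.
\end{proof}

\subsection{Tensoring with ideals}\label{partensor}

For a representation $V$ and an ideal $J$ of $A$, the tensor product $V \otimes_A J$ is a representation, with $K$ acting on $V$ and $A$ acting on $J$ from the right.

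\begin{Lem}\label{lemtensor}
If $V$ is finite (resp.\ bounded), then so are $V \otimes_A J$ and $\Tor^A_1(V, A/J)$.
\end{Lem}

\begin{proof}
The second representation is the kernel of $V \otimes_A J \lra V$, so we need only consider the first. If $J$ has $r$ generators as a left ideal, then $V \otimes_A J$ is a quotient of $V^r$ as a $K$-module. This settles the finite case. In particular, for $S$ finite simple, $S \otimes_A J$ is killed by an open ideal. The same ideal kills $(U \otimes_\kappa S) \otimes_A J$ for every $U$. The bounded case now follows from right exactness of $- \otimes_A J$.
\end{proof}

\begin{Thm}\label{thmtensor}
Suppose that $B = A/J$ is good.
\begin{enumerate}[1.]
\item The left $A$-module $B$ is $X$-flat.
\item If moreover $X(B)$ is pro-flat, then every finitely generated left $B$-module is $X$-flat as an $A$-module.
\end{enumerate}
\end{Thm}

\begin{proof}
Put $T_\fa = \Tor_1^A(X_\fa, B)$. For any bounded representation $W$ of $B$, the spectral sequence \eqref{eqsscolim} yields an exact sequence
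$$H^1_A(W) \lra \colim_\fb \Hom_{B_K}(T_\fb, W) \lra H^2_B(W).$$
The left term vanishes by Lemma \ref{lemH1}, and the right term vanishes because $B$ is good. So the colimit is zero. Now fix $\fa$. By Lemma \ref{lemtensor} and Remark \ref{remquot}, we may take $W = T_\fa$. The identity of $T_\fa$ becomes zero in the colimit, which means that $T_\fb \lra T_\fa$ is zero for some $\fb \subseteq \fa$. This proves the first statement.

For a finitely generated left $B$-module $M$, change of rings for $\Tor$ gives an exact sequence, natural in $\fa$,
$$T_\fa \otimes_B M \lra \Tor_1^A(X_\fa, M) \lra \Tor_1^B(B_K/\bar{\fa}, M).$$
The left system is pro-zero by the first statement. The right system is pro-zero by assumption and Remark \ref{remquot}. Hence so is the middle one.
\end{proof}

\begin{Rem}
The first statement says that
$$0 \lra X(A) \otimes_A J \lra X(A) \lra X(B) \lra 0$$
is exact up to pro-zero systems. For $J^2 = 0$, this is the counterpart of the sequence of a flat deformation used in \cite[\S 4.2]{BLM}. There its exactness is part of the hypotheses, whereas here it is produced by the induction.
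\end{Rem}

\subsection{Simple representations under external tensoring}\label{parexternal}

In Theorem \ref{thmtensor} the representation $W = T_\fa$ need not be finite. We therefore have to prove acyclicity of $U \otimes_\kappa S$ for arbitrary $U$. This rests on the following fact from commutative algebra.

\begin{Lem}\label{lemlocal}
Let $k_0 \subseteq F$ be a separable or finitely generated field extension, and let $F \lra \kappa$ be a $k_0$-embedding. Let $(R, \fm)$ be the localisation of $\kappa \otimes_{k_0} F$ at the kernel of the induced map to $\kappa$. For every $R$-module $W$ killed by $\fm$ and every $i \geq 1$, we have
$$\colim_n \Ext^i_R(R/\fm^n, W) = 0.$$
\end{Lem}

\begin{proof}
If $F$ is finitely generated, then $R$ is Noetherian. The colimit is then the $i$th local cohomology of an $\fm$-torsion module, which vanishes \cite[1.3.8 and 2.1.7]{BS}.

Suppose $F$ is separable. We have
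$$\Ext^i_R(R/\fm^n, W) \cong \Hom_\kappa(\Tor_i^R(R/\fm^n, \kappa), W),$$
so it suffices to show that for all $n \geq 1$ the map
\begin{equation}\label{eqtrans}
\Tor_i^R(R/\fm^{n+1}, \kappa) \lra \Tor_i^R(R/\fm^{n}, \kappa)
\end{equation}
is zero. This map is the filtered colimit of the corresponding maps for the finitely generated subextensions of $F$. We may thus assume that $F$ is finitely generated and separable, in which case $R$ is a regular local ring.

A regular system of parameters defines a flat homomorphism from $D = \kappa[t_1, \dots, t_d]$ to $R$, and
$$\Tor_i^R(R/\fm^n, \kappa) \cong \Tor_i^D(D/(t_1, \dots, t_d)^n, \kappa).$$
The right hand side is graded. It lies in degrees $\leq n+i-1$ by the Koszul resolution of $\kappa$, and in degrees $\geq n+i-1$ by the minimal resolution of the first argument. The map \eqref{eqtrans} preserves degrees, so it is zero.
\end{proof}

\begin{Prop}\label{propgeneric}
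Let $A$ be admissible and let $S$ be a finite simple representation with $P_S = 0$. Then $W = U \otimes_\kappa S$ is acyclic for every $\kappa$-vector space $U$.
\end{Prop}

\begin{proof}
The ring $A$ is prime, so $A_K = \kappa \otimes_{k_0} A$. Let $Z$, $F$ and $Q$ be as in \S \ref{parprime}. By Schur's lemma, $Z$ acts on $S$ through a homomorphism $Z \lra \kappa$. This is injective and therefore extends to $F$. Let $\fn$ be the kernel of the induced map $Z_K \lra \kappa$, and let $(R, \fm)$ be the localisation of $Z_K$ at $\fn$. The nonzero elements of $Z$ are invertible in $R$, so $R$ is the ring of Lemma \ref{lemlocal}. The central localisation
$$Q' = R \otimes_{Z_K} A_K \cong R \otimes_F Q$$
is free over $R$, and $W$ is a $Q'$-module. Hence for every representation $V$,
\begin{equation}\label{eqloc}
\Ext^i_{A_K}(V, W) \cong \Ext^i_{Q'}(V \otimes_{A_K} Q', W).
\end{equation}

The algebra $A_K/\fn A_K \cong \kappa \otimes_F Q$ is simple, so $\fm_S = \fn A_K$ and $\fm_S Q' = \fm Q'$. On a finite simple representation $S' \not\cong S$, the ring $Z_K$ must then act through a character with kernel different from $\fn$. Thus $\fm_{S'} Q' = Q'$. It follows that the products $\fm_{S_1} \cdots \fm_{S_r}$ extend precisely to the ideals $\fm^n Q'$ with $n \geq 0$. By \eqref{eqloc} and freeness of $Q'$ over $R$,
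$$H^i_A(W) \cong \colim_n \Ext^i_{Q'}(Q'/\fm^n Q', W) \cong \colim_n \Ext^i_R(R/\fm^n, W).$$
This vanishes for $i \geq 1$ by Lemma \ref{lemlocal}.
\end{proof}

\subsection{Extensions}\label{parext}

As in \cite[\S 3.3]{BLM}, our conditions were phrased so that long exact sequences apply to them.

\begin{Prop}\label{propext}
The following classes are closed under extensions:
\begin{enumerate}[1.]
\item the acyclic representations;
\item the $X$-flat left $A$-modules;
\item the separated finitely generated left $A$-modules, provided that $X$ is pro-flat.
\end{enumerate}
\end{Prop}

\begin{proof}
The first two statements follow from the long exact sequences for $H^*_A$ and $\Tor^A_*$. For the third, let $0 \to M' \to M \to M'' \to 0$ be exact with $M'$ and $M''$ finitely generated and separated. Choose $\fa$ such that the maps of Definition \ref{defflat} are injective for both. Then choose $\fb \subseteq \fa$ such that $\Tor_1^A(X_\fb, M'') \lra \Tor_1^A(X_\fa, M'')$ is zero.

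Suppose $1 \otimes m = 0$ in $X_\fb \otimes_A M$. The image of $m$ in $M''$ vanishes, so $m \in M'$. The element $1 \otimes m$ of $X_\fb \otimes_A M'$ comes from $\Tor_1^A(X_\fb, M'')$, and so it maps to zero in $X_\fa \otimes_A M'$. Hence $m = 0$.
\end{proof}

\section{Embeddings of Noetherian PI rings}\label{parparemb}

We now assemble the results of \S \ref{parparstab}. The induction is carried out in \S \ref{parflat}, and it embeds an admissible algebra in an almost finite one. Weak representability is deduced in \S \ref{parcomm}. In \S \ref{parfield} we examine when the coefficients can be taken in a field.

\subsection{Flatness of the universal tower}\label{parflat}

\begin{Thm}\label{thmflat}
Every admissible $k$-algebra $A$ is good, and its universal tower $X$ is pro-flat.
\end{Thm}

\begin{proof}
The statement is trivial for the zero ring. By Noetherian induction, we may assume that $A \neq 0$ and that the statement holds for $A/J$ whenever $J \neq 0$. By Theorem \ref{thmtensor}, every finitely generated left $A$-module with nonzero annihilator is then $X$-flat.

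Let $M$ be any finitely generated left $A$-module. If $A$ is not prime, there are nonzero ideals $I$ and $J$ with $IJ = 0$. Both ends of
$$0 \lra JM \lra M \lra M/JM \lra 0$$
have nonzero annihilator, so $M$ is $X$-flat by Proposition \ref{propext}.

Suppose $A$ is prime, with $Z$, $F$ and $Q$ as in \S \ref{parprime}. The $Z$-torsion submodule of $M$ is finitely generated, and hence killed by a nonzero element of $Z$. By Proposition \ref{propext} we may therefore assume that $M$ is torsion free. Choose a surjection $f: A^r \lra M$. Since $Q$ is semisimple, $F \otimes_Z f$ has a section. Clearing denominators, we find an $A$-linear map $s: M \lra A^r$ and a nonzero $c \in Z$ with $fs = c \cdot \mathrm{id}_M$. So multiplication by $c$ on $M$ induces zero on $\Tor_1^A(X_\fa, M)$. The sequence
$$0 \lra M \overset{c}{\lra} M \lra M/cM \lra 0$$
now embeds the system $\Tor_1^A(X_\fa, M)$ in the pro-zero system $\Tor_1^A(X_\fa, M/cM)$. This proves that $X$ is pro-flat.

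To see that $A$ is good, it suffices by Proposition \ref{propext} to show that $W = U \otimes_\kappa S$ is acyclic for $S$ finite simple. If $P_S = 0$, this is Proposition \ref{propgeneric}. Otherwise, Proposition \ref{propbase} gives $H^i_A(W) \cong H^i_{A/P_S}(W)$, which vanishes for $i \geq 1$ by the induction hypothesis.
\end{proof}

\begin{Thm}\label{thmsep}
Let $A$ be an admissible $k$-algebra, and choose $K$ such that every $F_P$ embeds in $\kappa$ over $k_0$. Then every finitely generated left $A$-module is separated. In particular, the $k$-algebra homomorphism $A \lra X_\fa$ is injective for some open ideal $\fa$.
\end{Thm}

Such a choice of $K$ is always possible, by taking $\kappa$ of transcendence degree at least $|A|$ over $k_0$.

\begin{proof}
By Theorem \ref{thmflat}, Proposition \ref{propext} and Lemma \ref{lemfilt}, it suffices to treat a torsion free $A/P$-module $M$. Fix an embedding $F_P \lra \kappa$. The matrix algebra
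$$\kappa \otimes_{F_P} Q_P \cong \kappa \otimes_{Z_P} A/P$$
is a quotient of $A_K$, so it equals $X_\fa$ for an open ideal $\fa$. We have $X_\fa \otimes_A M \cong \kappa \otimes_{Z_P} M$, and both maps in $M \lra F_P \otimes_{Z_P} M \lra \kappa \otimes_{Z_P} M$ are injective.
\end{proof}

\subsection{Embeddings over commutative rings}\label{parcomm}

\begin{Thm}\label{thmmain}
Let $A$ be a left Noetherian PI ring containing a field. Then $A$ embeds in $M_n(C)$ for some $n$ and some commutative local ring $C$ with nilpotent maximal ideal. If $A$ is an admissible algebra over a field $k$, for instance if $k$ is perfect, this can be achieved with an embedding of $k$-algebras.
\end{Thm}

\begin{proof}
For an admissible algebra over a field, combine Theorem \ref{thmsep} with Proposition \ref{propmatrix}. In general, $A$ is admissible over its prime field by Example \ref{exadm}.
\end{proof}

\begin{Thm}\label{thmrings}
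Let $A$ be a left Noetherian PI ring.
\begin{enumerate}[1.]
\item The ring $A$ embeds in $\End_C(M)$ for some commutative ring $C$ and some finitely generated $C$-module $M$.
\item If $A$ has no element of additive order $p^2$ for any prime $p$, then $A$ is weakly representable.
\end{enumerate}
\end{Thm}

\begin{proof}
The additive torsion subgroup of $A$ is a finitely generated left ideal, so it has a finite exponent $m = \prod_p p^{e_p}$. It meets $mA$ trivially: if $ma$ is torsion then so is $a$, whence $ma = 0$. We obtain an embedding
$$A \lra (\mathbb{Q} \otimes_\Z A) \times \prod_{p \mid m} A/p^{e_p}A.$$
The factors are admissible over $\mathbb{Q}$ and $\Z/p^{e_p}$ respectively. By Theorem \ref{thmsep} and Proposition \ref{propend}, each of them embeds in a ring $\End_{C_i}(M_i)$ of the required kind. Take $C = \prod_i C_i$ and $M = \prod_i M_i$.

In the second statement $m$ is squarefree, so each nonzero factor contains a field. By Theorem \ref{thmmain} it embeds in some $M_{n_i}(C_i)$. Using block diagonal matrices, the product of these rings embeds in $M_n(\prod_i C_i)$ for any common multiple $n$ of the $n_i$.
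\end{proof}Bergman's ring $\End(\Z/p \oplus \Z/p^2)$ shows that the hypothesis in the second statement cannot be dropped.

\begin{Rem}
Almost finite algebras are closed under taking opposites, so both theorems also hold for right Noetherian PI rings.
\end{Rem}

\begin{Rem}
For $A$ as in Theorem \ref{thmmain} and $M$ a nonzero finitely generated left $A$-module, the ring $\End_A(M)$ is weakly representable as well. Indeed, by Theorem \ref{thmsep} it embeds in $\End_\Gamma(M')$, where $\Gamma = X_\fa$ for a suitable $\fa$ and $M' = \Gamma \otimes_A M$. This algebra is almost finite, because the endomorphisms with image in $NM'$ form a nilpotent ideal whose quotient embeds in $\End_K(M'/NM')$.
\end{Rem}

\subsection{Embeddings over fields}\label{parfield}

Whether the algebras $X_\fa$ are finite dimensional is controlled by the K\"ahler differentials of the fields $F_P$.

\begin{Thm}\label{thmfield}
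Let $A$ be an admissible algebra over a field $k$ such that $\Omega_{F_P/k}$ is finite dimensional over $F_P$ for every prime ideal $P$. Then $A$ embeds as a $k$-algebra in $M_n(K)$ for some extension field $K$. This applies to a left Noetherian PI $k$-algebra $A$ in each of the following cases:
\begin{enumerate}[1.]
\item $A$ is finitely generated;
\item $k$ is perfect and $A$ has finite Gelfand--Kirillov dimension.
\end{enumerate}
\end{Thm}

The first case is the theorem of Anan'in \cite{Ana92}.

\begin{proof}
By Theorem \ref{thmsep}, it is enough to show that every $X_\fa$ is finite dimensional over $K = \kappa$.

We claim that $\Ext^1_{A_K}(V, S)$ is finite dimensional for $V$ finite and $S$ finite simple. For $B = A/P_S$, the spectral sequence \eqref{eqss} gives an exact sequence
$$\Ext^1_{B_K}(V \otimes_A B, S) \lra \Ext^1_{A_K}(V, S) \lra \Hom_{B_K}(\Tor_1^A(V, B), S).$$
The right term is finite dimensional by Lemma \ref{lemtensor}. We may thus assume that $P_S = 0$, and further that $V$ is simple. Adopt the notation of the proof of Proposition \ref{propgeneric}. If $V \not\cong S$, then $V \otimes_{A_K} Q' = 0$ and the group vanishes by \eqref{eqloc}. If $V \cong S$, then $V$ is a direct summand of $Q'/\fm Q'$, so the group is a direct summand of
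$$\Ext^1_{Q'}(Q'/\fm Q', S) \cong \Ext^1_R(R/\fm, S) \cong \Hom_K(\fm/\fm^2, S).$$
As $\fm/\fm^2 \cong K \otimes_F \Omega_{F/k}$, the claim follows.

Now let $\fa$ be an ideal of finite codimension in $A_K$. The claim and the exact sequence
$$S \lra \Hom_{A_K}(\fa, S) \lra \Ext^1_{A_K}(A_K/\fa, S)$$
show that the middle term is finite dimensional. Since $\fa/\fa\fm_S$ is a direct sum of copies of $S$, the ideal $\fa\fm_S$ has finite codimension too. By induction, so does every product $\fm_{S_1} \cdots \fm_{S_r}$.

It remains to check the two cases. In both, $A$ is admissible by Example \ref{exadm}. In the first, that example also shows that $F_P$ is finitely generated. In the second, $\dim \Omega_{F_P/k}$ is at most the transcendence degree of $F_P$, since $k$ is perfect. The latter is the Gelfand--Kirillov dimension of $Z_P$, which is at most that of $A$.
\end{proof}

Our last example shows that some finiteness condition is needed in Theorem \ref{thmfield}, and that the ring $C$ in Theorem \ref{thmmain} cannot in general be Noetherian.

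\begin{Ex}\label{exdef}
Let $k$ be any field and put $F = k(x_1, y_1, x_2, y_2, \dots)$. For $f, g \in F$ the sum
$$\beta(f, g) = \sum_{i \geq 1} \frac{\partial f}{\partial x_i} \frac{\partial g}{\partial y_i}$$
is finite. Each term is a cup product of two derivations, so $\beta$ is a Hochschild $2$-cocycle. Let $A = F \oplus F\epsilon$ be the associated flat deformation of $F$ over $k[\epsilon]/(\epsilon^2)$, with multiplication
$$(f + f'\epsilon)(g + g'\epsilon) = fg + \big(fg' + f'g + \beta(f, g)\big)\epsilon.$$
This ring has length two on either side, and it satisfies the identity $[a, b][c, d] = 0$. In $A$ we have $[x_i, y_j] = \delta_{ij}\epsilon$.

Suppose $A \subseteq M_n(C)$ with $C$ commutative and Noetherian. The $C$-span of the $x_i$ is finitely generated, so some $x_j$ is a $C$-linear combination of $x_1, \dots, x_{j-1}$. Then $x_j$ commutes with $y_j$, a contradiction. Hence $A$ is not representable. In characteristic $p$, the ring $A$ is a locally finite dimensional algebra over its central subfield $F^p$. So perfectness is needed in the second case of Theorem \ref{thmfield}, even in Gelfand--Kirillov dimension zero.

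An embedding as in Theorem \ref{thmmain} can be written down directly. Let $C$ be the commutative $F$-algebra with basis $1, \zeta, \xi_1, \eta_1, \xi_2, \eta_2, \dots$, in which $\xi_i \eta_i = \zeta$ and all other products of basis elements different from $1$ vanish. Then
$$f + f'\epsilon \longmapsto \begin{pmatrix} f & \sum_i \frac{\partial f}{\partial x_i}\xi_i & f'\zeta \\[2pt] 0 & f & \sum_i \frac{\partial f}{\partial y_i}\eta_i \\[2pt] 0 & 0 & f \end{pmatrix}$$
is an injective homomorphism from $A$ to $M_3(C)$.
\end{Ex}

\end{document}
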